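\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\def\bR{\mathbb{R}}
\def\aa{\mathfrak{a}}
\def\cF{\mathcal{F}}
\def\cN{\mathcal{N}}
\def\cJ{\mathcal{J}}
\def\cL{\mathcal{L}}
\def\cU{\mathcal{U}}
\def\cI{\mathcal{I}}
\def\cE{\mathcal{E}}
\def\cS{\mathcal{S}}
\def\hh{\mathsf{h}}
\def\ph{\varphi}
\def\vr{\varrho}
\def\la{\langle}
\def\ra{\rangle}
\def\wt{\widetilde}
\def\Vx{V_{\rm ext}}
\def\Hmf{H_{\rm mf}}
\def\Sym{\operatorname{Sym}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\title{Gross--Pitaevskii Dynamics and Lee--Huang--Yang Energy\\ for Bose Gases with Bound States}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a Bose gas in the Gross--Pitaevskii regime, with a short-range interaction of arbitrary sign that may have bound states and need not be stable. For almost every coupling constant, we derive the Gross--Pitaevskii equation and prove that Bogoliubov theory approximates the many-body evolution in norm. In a trap, and for positive scattering length, the gas is metastable, with the Lee--Huang--Yang energy and the Bogoliubov excitation spectrum.
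\end{abstract}

\section{Introduction}

We study $N$ bosons in $\bR^3$ whose interaction may be attractive and may bind molecules. In the Gross--Pitaevskii regime they are described by the operator
\[
H_N=\sum_{j=1}^N\big(-\Delta_j+\Vx(x_j)\big)+\sum_{i<j}V_N(x_i-x_j),\qquad V_N(x)=N^2V(Nx),
\]
on $L^2_s(\bR^{3N})$. The external potential $\Vx$ is smooth and bounded below, with bounded derivatives of order two and higher; it may vanish. The interaction $V\in C_c^\infty(\bR^3)$ is real and radial. We impose no sign condition and no stability condition.

We only exclude resonances at zero energy. Let $\hh_n=\sum_{i\le n}-\Delta_i+\sum_{i<j\le n}V(X_i-X_j)$, with the centre of mass removed. Thus $\hh_2=-2\Delta+V$, and $\hh_3$ acts on functions of $X\in\bR^6$. We call $V$ \emph{non-resonant} if
\begin{itemize}
\item[(N2)] the equation $\hh_2v=0$ has no solution $v\neq0$ in $\dot H^1(\bR^3)$;
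\item[(N3)] $\sup_{0<\eta\le1}\eta^\gamma\,\|e^{-\nu|X|}(\hh_3-i\eta)^{-1}e^{-\nu|X|}\|<\infty$ for all $\nu,\gamma>0$.
\end{itemize}
By (N2) there is a unique solution of $\hh_2f=0$ with $f\to1$ at infinity. Far from the origin $f=1-\aa/|x|$, which defines the scattering length $\aa\in\bR$. If $\hh_2$ has radial bound states, then $f$ has nodes.

We fix a normalized solution $\ph\in C^1([0,t_0];\cS(\bR^3))$ of the Gross--Pitaevskii equation
\begin{equation}\label{eq:GP}
i\partial_t\ph_t=h_t\ph_t,\qquad h_t=-\Delta+\Vx+8\pi\aa|\ph_t|^2 .
\end{equation}
Our main result reads as follows.

\begin{theorem}\label{thm:main}
Let $V\in C_c^\infty(\bR^3)$ be real and radial.
\begin{itemize}
\item[(a)] The potential $\lambda V$ is non-resonant for almost every $\lambda>0$.
\item[(b)] Suppose that $V$ is non-resonant. Then the one-particle density matrix of $e^{-itH_N}\ph_0^{\otimes N}$ converges in trace norm to $|\ph_t\ra\la\ph_t|$ as $N\to\infty$, uniformly in $t\in[0,t_0]$.
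\end{itemize}
\end{theorem}

The mathematical theory of the dilute Bose gas deals with interactions for which the gas is the state of lowest energy. For $V\ge0$, the leading order of the energy is due to Dyson and to Lieb--Yngvason \cite{LY}. The Lee--Huang--Yang correction is established in \cite{YY,FS,BBCOS}, and condensation in the thermodynamic limit is the subject of the recent preprint \cite{OAI}. Potentials with a limited attractive part were treated in \cite{Lee,Yin}. Brooks, Oldenburg, Saint Aubin and Schlein \cite{BOSS} proved an upper bound containing Wu's third order term \cite{Wu}, for stable potentials without two-body bound states.

The situation is similar for the dynamics. Equation \eqref{eq:GP} was derived for $V\ge0$ by Erd\H{o}s, Schlein and Yau \cite{ESY}, and later in \cite{Pi,BdOS,BS}. A norm approximation was obtained by Caraci, Oldenburg and Schlein \cite{COS}. Jeblick and Pickl \cite{JP} allowed an attractive part, under conditions that keep the system stable. Focusing equations have been derived for softer scalings and in lower dimensions; see \cite{NN,Re}. We are not aware of an earlier derivation of \eqref{eq:GP} from $H_N$ for a potential with a bound state, or for $\aa<0$.

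The atoms used in experiments, however, do form molecules. A single two-body bound state already gives $\inf\sigma(H_N)\le-cN^3$, whereas the gas has energy of order $N$. Conservation of energy then says nothing about the gas, and the variational principle does not select it. Theorem \ref{thm:main} shows that \eqref{eq:GP} is nevertheless correct.

We will prove a stronger statement. Let $Q_t=1-|\ph_t\ra\la\ph_t|$, and let $\cF_t$ be the bosonic Fock space over $Q_tL^2$, with vacuum $\Omega$ and number operator $\cN$. Following \cite{LNS}, we define an isometry $\cU_{N,t}:L^2_s(\bR^{3N})\to\cF_t$ by mapping $\sum_n\ph_t^{\otimes(N-n)}\otimes_s\xi_n$ to $(\xi_0,\dots,\xi_N,0,\dots)$. In Bogoliubov theory, excitations follow the linear equation
\begin{equation}\label{eq:lin}
i\partial_tz=(h_t+K_1)z+K_2\bar z,\qquad K_1=8\pi\aa\,Q_t|\ph_t|^2Q_t,\quad K_2=8\pi\aa\,Q_t\ph_t^2\overline{Q_t}.
\end{equation}

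\begin{theorem}\label{thm:norm}
Let $V$ be non-resonant and set $\theta_N(t)=4\pi\aa(N+1)\int_0^t\|\ph_s\|_4^4ds$. There is a strongly continuous family of Bogoliubov transformations $\mathbb U_t:\cF_0\to\cF_t$, implementing the flow of \eqref{eq:lin}, such that for every $\xi\in\cF_0$
\[
\lim_{N\to\infty}\ \sup_{0\le t\le t_0}\big\|e^{-itH_N}\cU_{N,0}^*\xi-e^{i\theta_N(t)}\cU_{N,t}^*\mathbb U_t\xi\big\|=0 .
\]
The maps $\mathbb U_t$, including their phase, depend on $V$ only through $\aa$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (a) is Lemma \ref{lm:generic}. For (b), take $\xi=\Omega$ in Theorem \ref{thm:norm}. The set $\{\mathbb U_t\Omega\}$ is compact and $0\le\cN/N\le1$ on the range of $\cU_{N,t}$. Hence the expected fraction of particles orthogonal to $\ph_t$ tends to zero, uniformly in $t$.
\end{proof}

Theorem \ref{thm:norm} also gives a meaning to the ground state energy of a gas that is not the ground state. Let $\aa>0$ and $\Vx\ge c|x|^2-C$. Let $\ph>0$ be the normalized minimizer of $\int(|\nabla\ph|^2+\Vx\ph^2+4\pi\aa\ph^4)$, with minimum $e_{\rm GP}$ and chemical potential $\mu$, and let $\cU_N$ be the associated isometry. Let $\mathbb H$ be the Bogoliubov Hamiltonian, which generates \eqref{eq:lin} with $h$ replaced by $h-\mu$, normalized so that $\inf\sigma(\mathbb H)=0$. Its ground state is proportional to $\exp(\frac12\int k(x,y)a_x^*a_y^*)\Omega$ for a Hilbert--Schmidt kernel $k$.

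\begin{theorem}\label{thm:meta}
Let $V$ be non-resonant. In the setting just described, put
\begin{equation}\label{eq:LHY}
E_N=Ne_{\rm GP}-4\pi\aa\int\ph^4+4\pi\aa\int\ph(x)^2\Big[k(x,y)+\frac{\aa\,\ph(x)\ph(y)}{|x-y|}\Big]_{y=x}dx .
\end{equation}
Then $\cU_Ne^{-it(H_N-E_N)}\cU_N^*\to e^{-it\mathbb H}$ strongly, locally uniformly in $t$. In particular, if $\mathbb H\xi=E\xi$ and $\|\xi\|=1$, the spectral measure of $H_N-E_N$ in the state $\cU_N^*\xi$ converges weakly to $\delta_E$.
\end{theorem}

\textit{Remarks.} The last term in \eqref{eq:LHY} is the Lee--Huang--Yang correction. For $V\geq0$, the energy to this order and the low-lying spectrum were found in \cite{BBCS,NT,BSS}. Our results concern the Gross--Pitaevskii regime, not the thermodynamic limit, and we obtain no rate of convergence. In particular, \eqref{eq:LHY} does not resolve Wu's term, which has size $(\log N)/N$ here \cite{COSS}. If $V$ binds, three-body recombination is expected to give the levels a width of order $1/N$ \cite{FRS,ZT}. We only prove that the width tends to zero.

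Let us describe the proof informally. As no energy estimate is available, we use only unitarity, and look for a trial state with $\|(i\partial_t-H_N)\Psi\|$ close to zero. A Jastrow factor \cite{Ja} built from $f$ removes the two-body singularities. It leaves a mean-field operator, which leads to Bogoliubov theory, and a three-body error of norm $N^{1/2}$.

To cancel this error we solve the three-body problem at zero energy. The solution has a slow part, and a fast part that describes a molecule and an atom flying apart with velocity of order $N$. The fast part has to be followed until it has left the cloud. On their way, the two fragments hit other atoms, and this creates a new error of order one. We remove it with a four-body term that makes the fast wave vanish whenever an atom approaches one of the fragments. This term is built from free spherical waves, so no information about collisions between atoms and molecules is needed.

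Section \ref{sec:trial} defines the trial state. Section \ref{sec:evol} computes the action of $i\partial_t-H_N$ on it, and ends with the proofs of Theorems \ref{thm:norm} and \ref{thm:meta}.

\section{The trial state}\label{sec:trial}

We use the parameters
\[
\ell=(\log N)^{-10},\qquad\epsilon=10^{-3},\qquad R=N^{1/2+\epsilon},\qquad\eta=R^{-2},\qquad D=N^{1/50}.
\]
We write $A\lesssim B$ if $A\le C_\gamma N^\gamma B$ for every $\gamma>0$. A quantity is \emph{small} if it is $O(N^{-c})$ for some $c>0$. It is \emph{negligible} if it is $O(N^{-K})$ with $K$ as large as we wish. We fix a smooth radial cutoff $0\le\chi\le1$, equal to $1$ for $|x|\le1/2$ and to $0$ for $|x|\ge1$, in any dimension.

\subsection{Three-body scattering at zero energy}

For each pair $\alpha$ among three particles, let $x_\alpha$ be its relative coordinate, and $y_\alpha$ the position of the third particle relative to its centre. Then $\hh_3=T+W$, with $T=-2\Delta_{x_\alpha}-\frac32\Delta_{y_\alpha}$ and $W=\sum_\alpha V_\alpha$. We set $I_\alpha=W-V_\alpha$.

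The operator $\hh_2$ has finitely many orthonormal eigenfunctions $\phi_b$ with negative energies $-e_b$, and they decay exponentially. Let $P$ be the projection onto their span, and let $P_\alpha$ be $P$ acting on $x_\alpha$. We write $\Omega_b(p)=\frac32p^2-e_b$, where $p$ is the momentum conjugate to $y_\alpha$.

\begin{lemma}\label{lm:generic}
For almost every $\lambda>0$, the potential $\lambda V$ is non-resonant.
\end{lemma}

\begin{proof}
Condition (N2) fails only if $-1/\lambda$ is an eigenvalue of the compact operator $(-2\Delta)^{-1/2}V(-2\Delta)^{-1/2}$. For (N3) we use spectral averaging, as in \cite{SW}, with respect to the coefficient of the kinetic energy.

For $\delta>0$ and $\operatorname{Im}s\le0$, $s\ne0$, let $v=(sT+W-i\delta)^{-1}\phi$ and $F(s)=\la\phi,v\ra$. Then
\[
\operatorname{Im}F=|\operatorname{Im}s|\,\|T^{1/2}v\|^2+\delta\|v\|^2,\qquad|F|\le\|T^{-1/2}\phi\|\,\|T^{1/2}v\| .
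\]
So $\operatorname{Im}F$ is a non-negative harmonic function in the lower half-plane, and $|F(-i)|\le\|T^{-1/2}\phi\|^2$. The Poisson integral of its boundary values is at most $\operatorname{Im}F(-i)$. Put $s=1/\lambda$ and $E_\lambda(\delta)=\mathbf 1(|T+\lambda W|\le\delta)$. For compact $J\subset(0,\infty)$ we obtain
\[
\int_J\|E_\lambda(\delta)\phi\|^2d\lambda\le C\delta\,\|T^{-1/2}\phi\|^2 .
\]
The squared Hilbert--Schmidt norm of $T^{-1/2}\mathbf 1(T\le\Lambda^2)e^{-\nu|X|}$ is at most $C\Lambda^4$. Since $W$ is smooth, $\|E_\lambda(1)\mathbf 1(T>\Lambda^2)\|\le C_n\Lambda^{-n}$ for every $n$. With $\Lambda=\delta^{-\gamma}$, this gives $\int_J\|E_\lambda(\delta)e^{-\nu|X|}\|^2d\lambda\le C\delta^{1-4\gamma}$.

By the Borel--Cantelli lemma along $\delta=2^{-j}$, almost every $\lambda$ satisfies $\|E_\lambda(\delta)e^{-\nu|X|}\|^2\le C_\lambda\delta^{1-5\gamma}$ for all $\delta\le1$. A dyadic decomposition of $|T+\lambda W-i\eta|^{-1}$ gives (N3) with exponent $5\gamma$. It suffices to consider countably many $J,\nu,\gamma$.
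\end{proof}

From now on $V$ is non-resonant. The next lemma says that $\hh_3$ is coercive, apart from the molecules and a bounded region. The logarithmic partition in its proof is a device of Vugalter and Zhislin \cite{VZ}.

\begin{lemma}\label{lm:coer}
For sufficiently small $\nu>0$ and all $v\in H^1(\bR^6)$,
\[
c\|\nabla v\|^2\le\la v,\hh_3v\ra+C\sum_\alpha\|P_\alpha v\|^2+C\|e^{-\nu|X|}v\|^2 .
\]
\end{lemma}

\begin{proof}
For $C_1>\max e_b$ we have $\hh_2+C_1P\ge0$. We claim that $\hh_2+C_1P\ge-c\Delta$. The forms of $V$ and $P$ are weakly continuous on $\dot H^1$, so otherwise $(\hh_2+C_1P)v=0$ would have a solution $0\ne v\in\dot H^1$. Testing with $\phi_b$ gives $Pv=0$, in contradiction with (N2).

Let $\vartheta$ be smooth, equal to $0$ on $(-\infty,1]$ and to $\pi/2$ on $[2,\infty)$. For small $\delta>0$, the functions $\vartheta_\alpha=\vartheta(\delta\log(|X|/|x_\alpha|))$ have disjoint supports away from the origin. We apply the IMS formula with $j_\alpha=\sin\vartheta_\alpha$ and $j_0=\cos\sum_\alpha\vartheta_\alpha$. The localization error is at most $C\delta^2\sum_\alpha|x_\alpha|^{-2}\le C\delta^2T$, by Hardy's inequality, and $W-\sum_\alpha j_\alpha^2V_\alpha$ has compact support. Now use the two-body bound on $j_\alpha v$. Since $|x_\alpha|\ge c_\delta|X|$ on the support of $1-j_\alpha$, we have $\|P_\alpha(1-j_\alpha)v\|\le C\|e^{-\nu|X|}v\|$. This proves the lemma.
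\end{proof}

\subsection{Kernels of the two- and three-body corrections}

Let $\omega(x)=\aa\chi(x/\ell)/|x|$ and $f_N(x)=1-\chi(x/\ell)(1-f(Nx))$. Then
\begin{equation}\label{eq:scat}
(-2\Delta+V_N)f_N=U/N,\qquad U=2\Delta\omega+8\pi\aa\,\delta_0 .
\end{equation}
The function $U$ is smooth and supported in $\ell/2\le|x|\le\ell$. It satisfies $\|U\|_1\le C$ and $\int U=8\pi\aa$. Green's formula, applied to $\omega-\aa/|x|$, gives $\int U(x)|x|^{-1}dx=0$.

For $1/N\ll d\ll\ell$ put $w_d=-(1-\chi(x/d))\log(1-\omega/N)$. Then $f_Ne^{w_d}=1$ for $|x|\ge d$. With $d_0=N^{-9/10}$ and $d_1=R/N$ we define
\[
w=w_{d_0},\qquad f^c=f_Ne^{w},\qquad w^n=w-w_{d_1},\qquad f^n=f^ce^{-w^n}.
\]
So $f^c$ is the part of $f_N$ below the scale $d_0$, and $f^n$ is the part below $d_1$. The derivatives of order $j\geq 0$ of $f_N-1$, $f^c-1$, $f^n-1$, $w$ and $w^n$ are bounded by $C_jN^{-1}(|x|+1/N)^{-1-j}$.

With $\mathsf f_{ij}=f^n((X_i-X_j)/N)$, the three-body source is
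\[
r=-2\sum_{\rm cyclic}\mathsf f_{23}\,\nabla_1\mathsf f_{12}\cdot\nabla_1\mathsf f_{13}.
\]
It is supported in $|X|\le CR$. If $\{1,2\}$ is the closest pair, we combine the two terms that contain $\nabla\mathsf f_{12}$ and apply the mean value theorem. This gives
\begin{equation}\label{eq:r}
|r|\le C\,\big\la\min_\alpha|x_\alpha|\big\ra^{-1}\la X\ra^{-3},\qquad\text{hence}\qquad\|\la X\ra r\|^2\le C\log N .
\end{equation}

\begin{lemma}\label{lm:three}
There are symmetric functions $u,u_f,s,e$ on $\bR^6$ such that
\[
\hh_3u=r-s+e,\qquad(\hh_3-i\eta)u_f=s+\text{negligible},
\]
with the following properties.
\begin{itemize}
\item[(i)] The functions $u$ and $e$ are supported in $|X|\le CR$, and $\|\nabla u\|\lesssim D^{1/2}$, $\|e\|\lesssim\eta^{1/2}$, $|\int e|\lesssim N^{4/5}$.
\item[(ii)] The function $s$ is supported in $|X|\le CD$, and $\|s\|\lesssim D^{-1/2}$.
\item[(iii)] We have $u_f=\sum_{\alpha,b}\phi_b(x_\alpha)g_{\alpha b}(y_\alpha)$. Each $\hat g_{\alpha b}$ is supported in a fixed compact subset of $\bR^3\setminus\{0\}$, and $|\nabla^j\hat g_{\alpha b}|\lesssim|\Omega_b-i\eta|^{-1-j}$ for $j\le2$.
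\end{itemize}
In particular $\|\hat g_{\alpha b}\|_1\lesssim1$, $\|u_f\|\lesssim\eta^{-1/2}$ and $\||X|^2u_f\|\lesssim\eta^{-5/2}$.
\end{lemma}

\begin{proof}
We start with a general source $\varsigma$, and put $v=(\hh_3\mp i\eta)^{-1}\varsigma$ and $\mathsf l=\|e^{-\nu|X|}v\|$. For small $\nu$, the operators $P_\alpha I_\alpha$, $I_\alpha P_\alpha$ and $P_\alpha P_\beta$ ($\alpha\ne\beta$) stay bounded when multiplied on both sides by $e^{\nu|X|}$. Moreover $P_\alpha$ is bounded on the spaces with weights $e^{\pm\nu|X|}$ and $\la X\ra$. We have
\begin{equation}\label{eq:channel}
P_\alpha v=\sum_b\phi_b\otimes(\Omega_b\mp i\eta)^{-1}\sigma_{\alpha b},\qquad\sigma_{\alpha b}=\int\bar\phi_b\,(\varsigma-I_\alpha v)\,dx_\alpha .
\end{equation}
The remainder $v_0=v-\sum_\alpha P_\alpha v$ satisfies
\[
(\hh_3\mp i\eta)v_0=\varsigma-\sum_\alpha\big(P_\alpha\varsigma+[I_\alpha,P_\alpha]v\big),\qquad P_\alpha v_0=-\sum_{\beta\ne\alpha}P_\alpha P_\beta v .
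\]
Pair the first equation with $v_0$ and take the real part. Lemma \ref{lm:coer} and Hardy's inequality give
\begin{equation}\label{eq:v0}
\|\nabla v_0\|+\|\la y\ra\sigma_{\alpha b}\|\le C\big(\|\la X\ra\varsigma\|+\mathsf l\big).
\end{equation}

If $\varsigma=e^{-\nu|X|}\zeta$ with $\|\zeta\|=1$, then $\mathsf l\lesssim1$ by (N3). We recall that $\la y\ra^{-1}(\Omega_b\mp i\eta)^{-1}\la y\ra^{-1}$ is bounded uniformly in $\eta$ \cite{Ag}. So \eqref{eq:r}, \eqref{eq:channel} and \eqref{eq:v0} give $|\la v,r\ra|\lesssim1$ for all such $\zeta$. By duality, $\mathsf l\lesssim1$ also for $v=(\hh_3-i\eta)^{-1}r$. We consider this $v$ from now on.

Let $\zeta_b\in C_c^\infty(\bR^3\setminus\{0\})$ be radial and equal to $1$ near the sphere $\Omega_b=0$, and let $\sigma^\sharp=\zeta_b(p)\sigma_{\alpha b}$. The part of $\sigma_{\alpha b}$ coming from $I_\alpha v$ decays exponentially. The part coming from $r$ has $j$-th derivatives bounded by $C_j\la y\ra^{-2-j}$, so its Fourier transform is smooth away from zero. Hence all Schwartz seminorms of $\sigma^\sharp$ are $\lesssim1$.

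Let $v_s$ be the sum of $v_0$ and of the terms of \eqref{eq:channel} with the factor $1-\zeta_b$. Then $\|\nabla v_s\|\lesssim1$. We split the remaining terms as
\[
(\Omega_b-i\eta)^{-1}\sigma^\sharp=i\int_0^\infty\big[\chi(\tau/D)+(1-\chi(\tau/D))\big]e^{-i\tau(\Omega_b-i\eta)}\sigma^\sharp d\tau=g_m+g .
\]
The terms $g_m$ define a function $v_m$, and the terms $g$ define $u_f$. Thus $v=v_s+v_m+u_f$.

We have $|\hat g_m|\lesssim\min(D,|\Omega_b|^{-1})$, so $\|v_m\|_{H^1}\lesssim D^{1/2}$. An integration by parts in $\tau$ gives
\[
(\Omega_b-i\eta)\hat g=-\hat\sigma^\sharp\int_0^\infty\chi'(\tau)e^{-i\tau D(\Omega_b-i\eta)}d\tau .
\]
This implies (iii) and $\|(\Omega_b-i\eta)g\|\lesssim D^{-1/2}$. The free dispersive estimate gives $\|g\|_\infty\lesssim\int_{D/2}^\infty\tau^{-3/2}d\tau\lesssim D^{-1/2}$. Therefore
\[
(\hh_3-i\eta)u_f=\sum_{\alpha,b}\big[\phi_b\otimes(\Omega_b-i\eta)g+I_\alpha\,\phi_b\otimes g\big]
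\]
has norm $\lesssim D^{-1/2}$. By non-stationary phase, this function and $v_m$ are negligible outside a ball of radius $CD$. We let $s$ be its restriction to that ball.

Finally, put $u=\chi_R(v_s+v_m)$, where $\chi_R=\chi(X/CR)$ equals $1$ on the support of $r$. Up to a negligible term, $e=i\eta u+[T,\chi_R]v_s$. Hardy's inequality gives $\|e\|\lesssim\eta R+\eta D^{1/2}+R^{-1}\lesssim\eta^{1/2}$.

To bound $\int e=\int(Wu-r+s)$, we use $|\int Wu|\le CR^{3/2}\|\nabla u\|$ and $\|s\|_1\lesssim D^3$. In $\int r$ we may replace $\mathsf f_{23}$ by $\mathsf f_{23}-1$, since gradients integrate to zero. This gives $|\int r|\lesssim R$.
\end{proof}

\subsection{Kernel of the four-body correction}

We say that a function of the positions $X_1,\dots,X_k$ is \emph{grouped} if the particles can be divided into groups of at least two such that, on its support, each group has diameter at most $CN^{1/10}$. We say that it is \emph{almost grouped} if this holds for all particles but one. The remaining particle is called \emph{fast} if the Fourier transform in its variable vanishes in a fixed neighbourhood of zero. Up to a negligible error, each term of $u_f$ is almost grouped with a fast particle.

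\begin{lemma}\label{lm:four}
There is a translation invariant function $u_c(X_1,\dots,X_4)$, symmetric in its first three variables, with the following properties.
\begin{itemize}
\item[(i)] Up to a negligible error, it is a finite sum of grouped and almost grouped functions, and $\|u_c\|_{H^1}+\eta^2\||X|^2u_c\|\lesssim D^{1/2}\eta^{-1/2}$.
\item[(ii)] Up to a negligible error, $\hh_4u_c-\sum_{i\le3}V(X_i-X_4)u_f$ is a finite sum of functions of norm $\lesssim D^{-1/2}\eta^{-1/2}$. Each of them is grouped, or almost grouped with a fast particle.
\end{itemize}
\end{lemma}

\begin{proof}
Let $q$ range over a compact subset of $\bR^3\setminus\{0\}$. We truncate the expansion of $e^{iq\cdot y}$ in spherical waves:
\[
E_q(y)=\sum_{l\le(\log N)^3}i^l(2l+1)\,j_l(|q||y|)\,P_l(\hat q\cdot\hat y).
\]
Then $(\Delta+q^2)E_q=0$. Since $|j_l(t)|\le t^l/(2l+1)!!$, the difference $E_q-e^{iq\cdot y}$ is negligible for $|y|\le(\log N)^2$.

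Moreover, $E_q$ is the integral over $n\in S^2$ of $e^{i|q|n\cdot y}$ against a polynomial in $n\cdot\hat q$, whose derivatives of any fixed order are $\lesssim1$. An integration by parts in the polar angle gives $|E_q|+|\nabla_yE_q|\lesssim\la y\ra^{-1}$, and each derivative in $q$ costs a factor $\la y\ra$. Hence $\wt E_q=\chi(y/D)E_q$ satisfies
\begin{equation}\label{eq:Eq}
\|\wt E_q\|_\infty\lesssim1,\qquad\|\wt E_q\|_{H^1}\lesssim D^{1/2},\qquad\|(\Delta+q^2)\wt E_q\|\lesssim D^{-1/2}.
\end{equation}

Consider a term $\phi_b(X_1-X_2)\int\hat g(p)e^{ip\cdot(X_3-Y)}dp$ of $u_f$, where $Y=(X_1+X_2)/2$. We define
\begin{align*}
u^{\rm at}&=\phi_b(X_1-X_2)\int\hat g(p)\,e^{ip\cdot((X_3+X_4)/2-Y)}\,\wt E_{p/2}(X_3-X_4)\,dp,\\
u^{\rm mol}&=\phi_b(X_1-X_2)\int\hat g(p)\,e^{ip\cdot(X_3-(2Y+X_4)/3)}\,\wt E_{p/3}(X_4-Y)\,dp,
\end{align*}
and we let $u_c$ be the sum of $u^{\rm at}+u^{\rm mol}$ over all terms of $u_f$. Part (i) follows from \eqref{eq:Eq} and Plancherel's theorem.

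If $\wt E_q$ were replaced by the plane wave, both functions would equal the given term of $u_f$. Thus, up to negligible errors, $V_{34}u^{\rm at}$ and $(V_{14}+V_{24})u^{\rm mol}$ add up to $\sum_iV_{i4}$ times that term.

Next, the kinetic energy plus $V_{12}$ acts on the two integrands as multiplication by $\Omega_b(p)$, up to a constant times $(\Delta+q^2)\wt E_q$. The result has norm $\lesssim D^{1/2}\|\Omega_b\hat g\|+D^{-1/2}\|\hat g\|\lesssim D^{-1/2}\eta^{-1/2}$. For $u^{\rm at}$ it is grouped as $\{1,2\},\{3,4\}$. For $u^{\rm mol}$ it has the group $\{1,2,4\}$ and the fast particle $3$.

Each remaining potential forces all four particles into a ball of radius $CD$. Since $\|\hat g\|_1\lesssim1$, these terms are $\lesssim1$ pointwise, so their norm is $\lesssim D^{9/2}\le D^{-1/2}\eta^{-1/2}$.
\end{proof}

\subsection{The Jastrow factor}

We first build a trial state around a single product vector. Let $z\in C^1([0,t_0];\cS)$ with $z_t\perp\ph_t$, and set
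\begin{equation}\label{eq:prod}
\psi=\ph_t+z_t/\sqrt N,\qquad\Phi=e^{i\theta_N(t)}\psi^{\otimes N},\qquad\vr=|\ph_t|^2 .
\end{equation}
All estimates below are uniform in $t$, and depend on $z$ only through a bound on finitely many Schwartz seminorms of $z$ and $\partial_tz$.

For an even function $q$ we define the centred kernel
\[
\wt q(x,y)=q(x-y)-(q*\vr)(x)-(q*\vr)(y)+\int\vr\,(q*\vr),
\]
which satisfies $\int\wt q(x,y)\vr(y)dy=0$. The pair factor is $F_{ij}=f^c(x_i-x_j)e^{-\wt w(x_i,x_j)}$.

Products of the $F_{ij}$ can be huge on improbable configurations. We therefore always replace the product over a set $\mathsf E$ of pairs by its truncation
\begin{equation}\label{eq:trunc}
\Big(\sum_{G\subset\mathsf E,\,|G|\le m}\ \prod_{ij\in G}(f^c_{ij}-1)\Big)\sum_{n\le\log N}\frac{(-S_{\mathsf E})^n}{n!},\qquad S_{\mathsf E}=\sum_{ij\in\mathsf E}\wt w_{ij},
\end{equation}
where $m$ is a large constant. With this convention, for a set $I$ of at most four particles and $i\in I$, we put
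\[
\cJ=\prod_{i<j}F_{ij},\qquad\cL_i=\prod_{l\notin I}F_{il},\qquad\Xi_I=e^{i\theta_N}\prod_{j<l;\ j,l\notin I}F_{jl}\ \prod_{l\notin I}\psi(x_l).
\]

\begin{lemma}\label{lm:J}
Fix the positions of a bounded number of particles, and let the others be independent with density $|\psi|^2/\|\psi\|^2$. Consider one of the three products above, possibly with a bounded number of factors omitted, and let $m$ be large enough.

Outside an event of negligible probability, we have $|S_{\mathsf E}|\le1/\log N$, the truncation \eqref{eq:trunc} is bounded by a constant, and it agrees with the full product up to a negligible error. The agreement also holds for derivatives of first order in $t$ and of order at most two in the positions. The truncation and these derivatives have $L^4$ norms $O(N^C)$, with $C$ independent of $m$.

Moreover $\|\cL_i-1\|_{L^2}\lesssim N^{-1/2}$. If no position is fixed, then $|\cJ-1|\le C/\log N$ outside an event of probability $O(N^{-7/10})$.
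\end{lemma}

\begin{proof}
Let $n_c$ be the number of pairs at distance at most $d_0$. Any $n$ such pairs contain a forest with at least $\sqrt n$ edges, and each edge of a forest with a free endpoint contributes a factor $CN^2d_0^3=CN^{-7/10}$ to a union bound. So all moments of $n_c$ are bounded, and $n_c>m-10$ has negligible probability for large $m$.

For a symmetric kernel $q$ with vanishing marginals and $p\ge2$, the inequality of Gin\'e, Lata{\l}a and Zinn \cite{GLZ} implies
\[
\Big\|\sum_{i<j}q(x_i,x_j)\Big\|_{L^p}\le Cp^2\Big(N\|q\|_{L^2}+N^{1/2}\sup_x\|q(x,\cdot)\|_{L^2}+\|q\|_\infty\Big).
\]
For $\wt w$, recentred with respect to $|\psi|^2/\|\psi\|^2$, the bracket is $O(\ell^{1/2})$. Since $|\psi|^2-\vr=O(N^{-1/2})$, the recentring changes $S_{\mathsf E}$ by a constant $O(\ell^2)$ and by a sum of independent centred terms with $L^p$ norm $O(p\ell^2)$. A sum $\sum_l\wt w(x_i,x_l)$ with $x_i$ fixed has $L^p$ norm $O(pN^{-1/10})$, by Rosenthal's inequality, and $L^2$ norm $O(N^{-1/2})$.

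Hence $\|S_{\mathsf E}\|_{L^p}\le C(\log N)^{-3}$ for $p\le C\log N$. All claims follow from these bounds, Markov's inequality and Taylor's formula.
\end{proof}

In norm estimates, we can therefore differentiate truncated products as if they were full products, and bound them by a constant. The price is a negligible error. Particles on which $\psi$ gets differentiated are counted among the fixed ones.

For a triple $I$ with centre of mass $\bar x_I$, let
\begin{equation}\label{eq:Z}
Z_I=\prod_{i<j\in I}e^{-(\wt w-w^n)_{ij}}\ \prod_{i\in I}\psi(x_i)\cL_i\ \cdot\ \Xi_I .
\end{equation}
This is $\cJ\Phi$ with the three factors $f^n$ inside $I$ removed. Our trial state is $\Psi=\cJ\Phi+\Psi_s+\Psi_f+\Psi_c$, where
\begin{equation}\label{eq:trial}
\begin{split}
\Psi_s&=-\sum_Iu(Nx_I)Z_I,\qquad\Psi_f=-\sum_Iu_f(Nx_I)\,\ph_t(\bar x_I)^3\,\Xi_I,\\
\Psi_c&=\sum_I\sum_{l\notin I}u_c(Nx_I,Nx_l)\,\ph_t(\bar x_I)^3\ph_t(x_l)\,\Xi_{I\cup\{l\}} .
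\end{split}
\end{equation}
It is symmetric, belongs to the domain of $H_N$, and is continuously differentiable in $t$.

\subsection{Norms of sums over particles}

Let $p_j$ be the orthogonal projection onto $\psi$ in the variable $x_j$, and let $p_A=\prod_{j\in A}p_j$. We say that a vector has at most $n$ excitations if every product of $n+1$ distinct factors $1-p_j$ annihilates it. Thanks to the truncation \eqref{eq:trunc}, the vectors $\cJ\Phi$, $Z_I$ and $\Xi_I$ have $O(\log N)$ excitations. This remains true after applying $i\partial_t-H_N$.

If $\Upsilon$ is symmetric in $x_{k+1},\dots,x_N$, we write $\Sym\Upsilon$ for its sum over all ways of assigning distinct particles to the first $k$ variables. The following bound is a version of Hoeffding's decomposition \cite{Ho}.

\begin{lemma}\label{lm:sym}
If $k\le4$ and $\Upsilon$ has $O(\log N)$ excitations, then
\[
\|\Sym\Upsilon\|\lesssim N^{k/2}\sum_{A\subset\{1,\dots,k\}}N^{|A|/2}\|p_A\Upsilon\| .
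\]
\end{lemma}

\begin{proof}
Consider the component $p_A\prod_{j\le k,\,j\notin A}(1-p_j)\Upsilon$. We bound the sum over the particles assigned to $A$ by the triangle inequality, at the cost $N^{|A|}$. The other $k-|A|$ particles are excited. For a given set of excited particles they can be chosen in $\lesssim1$ ways. By the Cauchy--Schwarz inequality, their sum therefore costs $\lesssim N^{(k-|A|)/2}$.
\end{proof}

Let $\|Y\|_{(k)}$ be the $L^2$ norm in $x_{k+1},\dots,x_N$, at fixed $x_1,\dots,x_k$. Bounds on this norm always hold with a square integrable weight in the centre of mass of the first $\min(k,3)$ particles. The weight comes from $\ph$ or $\psi$, and we do not write it.

Let $\Upsilon=v(Nx_1,\dots,Nx_k)Y$, with $v$ translation invariant and $\|Y\|_{(k)}\lesssim1$. Then $\|\Upsilon\|\lesssim N^{-3(k-1)/2}\|v\|$. If $x_j$ is confined to distance $d$ from a variable that is not integrated, the Cauchy--Schwarz inequality shows that $p_j$ gains a factor $d^{3/2}$. This gives the following three rules.
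\begin{itemize}
\item[(S1)] If $k=3$ and $v$ is supported in $|X|\le CR$, then $\|\Sym\Upsilon\|\lesssim N^{-3/2+3\epsilon}\|v\|$. The sets $A\ne\{1,2,3\}$ contribute only $N^{-3/2}\|v\|$.
\item[(S2)] If $v$ is grouped, then $\|\Sym\Upsilon\|\lesssim N^{3/2-k}\|v\|$.
\item[(S3)] If $v$ is almost grouped, then $\|\Sym\Upsilon\|\lesssim N^{2-k}\|v\|$. Suppose in addition that the remaining particle $j$ is fast, and that $Y$ depends on $x_j$ only through a factor $\ph(\bar x)^3$. Then the bound of (S2) holds.
\end{itemize}
For the last claim, write $v=\Delta_j\wt v$ with $\|\wt v\|\le C\|v\|$. An integration by parts shows that $p_j$ gains a factor $N^{-2}$.

\section{Evolution of the trial state}\label{sec:evol}

\subsection{Action of the Jastrow factor on $H_N$}

Conjugation with $\cJ$ will produce the two-body operator
\begin{gather*}
B=U(x_1-x_2)+\sum_{j=1,2}\big(2\nabla_j\wt\omega\cdot\nabla_j-(\Delta\omega*\vr)(x_j)\big)+i\partial_t\wt\omega-2G,\\
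G(x_1,x_2)=\int\vr(x)\,\nabla_x\wt\omega(x,x_1)\cdot\nabla_x\wt\omega(x,x_2)\,dx .
\end{gather*}
It is not symmetric. It maps smooth symmetric functions to $L^2$, because $(\nabla_1-\nabla_2)$ applied to such a function vanishes on the diagonal. We define
\[
\Hmf=\sum_j\big(-\Delta_j+\Vx(x_j)\big)+\frac1{N-1}\sum_{i<j}B_{ij}+\mathsf e_N(t).
\]
Here $\mathsf e_N$ is a number independent of $z$, to be fixed in Lemma \ref{lm:conj}, with
\begin{equation}\label{eq:eN}
\mathsf e_N=\tfrac12\int\vr\,\big((U\omega)*\vr\big)-4\pi\aa\int\vr^2+O(\ell).
\end{equation}

Let $\la\ph|_2$ denote the partial inner product with $\ph_t$ in the second variable. We set
\[
K_1^\ell\zeta=Q\la\ph|_2B(\ph\otimes Q\zeta),\qquad K_2^\ell=Q^{\otimes2}B\ph^{\otimes2},\qquad\wt K_2^\ell=Q^{\otimes2}B^*\ph^{\otimes2},
\]
and we identify kernels with operators. These define the quadratic operator
\[
\mathbb G=d\Gamma(h+K_1^\ell)+\tfrac12\int\Big(K_2^\ell(x,y)\,a_x^*a_y^*+\overline{\wt K_2^\ell(x,y)}\,a_xa_y\Big)+\mathsf e_N+4\pi\aa\int\vr^2 .
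\]
Finally, let $\cI_t=\cU_{N,t}^*d_N(\cN)$, where $d_N(n)^2=N!/((N-n)!\,N^n)$. This is a contraction, and $\cI_te^{a^*(z)}\Omega=\psi^{\otimes N}$.

\begin{lemma}\label{lm:G}
For $\Phi$ as in \eqref{eq:prod},
\[
\big\|(i\partial_t-\Hmf)\Phi-e^{i\theta_N}\cI_t(i\partial_t-\mathbb G)e^{a^*(z)}\Omega\big\|\lesssim N^{-1/2},
\]
and both terms have norm $\lesssim1$. Moreover, with errors in $L^2(\bR^6)$,
\begin{equation}\label{eq:Bphi}
B\ph^{\otimes2}=U\ph^{\otimes2}+O(\ell^{1/2}),\qquad B^*\ph^{\otimes2}=(16\pi\aa\delta_0-U)\ph^{\otimes2}+O(\ell^{1/2}).
\end{equation}
The operators $K_1^\ell$ and $\wt K_2^\ell$ are uniformly bounded. They converge strongly, together with their adjoints and uniformly in $t$, to $K_1$ and $K_2$.
\end{lemma}

\begin{proof}
The continuity equation for \eqref{eq:GP} gives
\[
2\int\nabla_y\wt\omega(x,y)\cdot\bar\ph\nabla\ph\,dy=\int\wt\omega(x,y)\,(i\partial_t\vr-\Delta\vr)\,dy .
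\]
Since $\int\wt\omega\vr\,dy=0$, we have $\int\vr\,\partial_t\wt\omega\,dy=-\int\wt\omega\,\partial_t\vr\,dy$ and $\int G\vr\,dx_2=0$. With \eqref{eq:scat}, we obtain for smooth $\zeta$
\begin{equation}\label{eq:direct}
\la\ph|_2B(\zeta\otimes\ph)=\big((U-2\Delta\omega)*\vr\big)\zeta=8\pi\aa\vr\,\zeta .
\end{equation}

We decompose each one-particle vector with the projection $Q'=1-|\psi\ra\la\ph|$ onto $\{\ph\}^\perp$. Put $b=B\psi^{\otimes2}$, $b_1=\la\ph|_2b$ and $\mathsf d=(i\partial_t+\Delta-\Vx)\psi$. Differentiating $\cI_te^{a^*(z)}\Omega=\psi^{\otimes N}$ with respect to $z$, we find that $(i\partial_t-\Hmf+\mathsf e_N)\psi^{\otimes N}$ equals
\[
\cI_t\Big[N\la\ph,\mathsf d-\tfrac12b_1\ra+\sqrt N\,a^*\big(Q'(\mathsf d-b_1)\big)-\frac{N}{2(N-1)}\int(Q'^{\otimes2}b)\,a^*a^*\Big]e^{a^*(z)}\Omega .
\]
By \eqref{eq:GP} and \eqref{eq:direct},
\begin{align*}
\mathsf d&=8\pi\aa\vr\,\psi+N^{-1/2}(i\partial_t-h)z,\\
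b_1&=8\pi\aa\vr\,\psi+N^{-1/2}\la\ph|_2B(\ph\otimes z)+N^{-1}\la\ph|_2Bz^{\otimes2}.
\end{align*}
Also $(i\partial_t-h)z\perp\ph$, and $\la\ph^{\otimes2},B\,\ph\otimes z\ra=8\pi\aa\la\ph,\vr z\ra$ by \eqref{eq:direct}. So the scalar in the bracket is $4\pi\aa N\int\vr^2-\frac12\la\ph^{\otimes2},Bz^{\otimes2}\ra$. In the other two terms we use $Q'=Q+O(N^{-1/2})$. Taking $\theta_N$ into account proves the first claim.

We have $\|\,|x|\nabla\omega\|_2\le C\ell^{1/2}$ and $\|\nabla\omega\|_1\le C\ell$. All derivatives of $\omega*\vr$ are $O(\ell^2)$, and $\|G\ph^{\otimes2}\|\le C\ell^{1/2}$. The adjoint of $2\nabla\omega\cdot(\nabla_1-\nabla_2)$ is $-2\nabla\omega\cdot(\nabla_1-\nabla_2)-4\Delta\omega$. This gives \eqref{eq:Bphi}.

In the same way, an integration by parts shows that $K_1^\ell$ equals $Q\ph\,[(U-2\Delta\omega)*]\,\bar\ph Q=K_1$, up to an operator of norm $O(\ell^{1/2})$. Finally, convolution with $U$ is bounded and converges strongly to $8\pi\aa$.
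\end{proof}

\begin{lemma}\label{lm:conj}
There is a number $\mathsf e_N$ satisfying \eqref{eq:eN} such that, up to a small error,
\begin{equation}\label{eq:conj}
(i\partial_t-H_N)\cJ\Phi=\cJ(i\partial_t-\Hmf)\Phi-N^2\sum_Ir(Nx_I)Z_I .
\end{equation}
If $|I|\in\{3,4\}$ and $H_{I^c}$ is the Hamiltonian of the particles outside $I$, then
\begin{equation}\label{eq:bath}
\|(i\partial_t-H_{I^c})\Xi_I\|\lesssim N^{1/2+3\epsilon}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\beta=w*\vr$ and $\mathsf c_{jk}=(\nabla f^c/f^c)(x_j-x_k)$. Division by $f^c$ means that this factor is omitted from $\cJ$. We also write
\[
g_{jk}=\nabla w(x_j-x_k),\quad g^n_{jk}=\nabla w^n(x_j-x_k),\quad\wt g_{jk}=g_{jk}-\nabla\beta(x_j),\quad\mathsf g=\wt g-g^n .
\]
Then $\nabla_jF_{jk}=(\mathsf c_{jk}-\wt g_{jk})F_{jk}$ and $\nabla f^n=(\mathsf c-g^n)f^n$. Let $G^w$ be defined like $G$, with $w$ in place of $\omega$. The product rule and \eqref{eq:scat} give
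\[
(H_N-i\partial_t)\cJ\Phi=\cJ\Big(\sum_j(-\Delta_j+\Vx)+\sum_{j<k}\mathcal B_{jk}-i\partial_t\Big)\Phi+N^2\sum_Ir(Nx_I)Z_I+\cE_1+\cE_2,
\]
where
\begin{align*}
\mathcal B_{12}={}&\frac U{Nf_N}+2\wt g_{12}\cdot\nabla_1+2\wt g_{21}\cdot\nabla_2-\Delta\beta(x_1)-\Delta\beta(x_2)+i\partial_t\wt w-2(N-2)G^w\\
&+2g_{12}\cdot\big(\nabla\beta(x_1)-\nabla\beta(x_2)\big)-|\nabla\beta(x_1)|^2-|\nabla\beta(x_2)|^2,\\
\cE_1={}&-2\cJ\sum_{j<k}\mathsf c_{jk}\cdot\Big[\nabla_j-\nabla_k+\nabla\beta(x_j)-\nabla\beta(x_k)-\sum_{l\ne j,k}(\mathsf g_{jl}-\mathsf g_{kl})\Big]\Phi,\\
\cE_2={}&-\cJ\sum_j\sum_{k\ne l;\ k,l\ne j}\big(\wt g_{jk}\cdot\wt g_{jl}-G^w_{kl}-g^n_{jk}\cdot g^n_{jl}\big)\Phi .
\end{align*}

\emph{The term $\cE_1$.} Fix $x_j$ and $x_k$ at distance at most $d_0$. The sum over $l$ has mean $O(|x_j-x_k|)$. Its variance is at most $CN|x_j-x_k|^2\|\nabla^2w_{d_1}\|_2^2\le C|x_j-x_k|^2N^{1/2}$. So the bracket applied to $\Phi$ has conditional norm $\lesssim|x_j-x_k|N^{1/4}$. Since $\|\,|x|\nabla f^c\|_2\le CN^{-1}d_0^{1/2}$, rule (S2) gives $\|\cE_1\|\lesssim d_0^{1/2}N^{1/4}=N^{-1/5}$.

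\emph{The term $\cE_2$.} Let $\mathsf t$ and $\mathsf t^n$ be the symmetrizations of $g_{12}\cdot g_{13}$ and $g^n_{12}\cdot g^n_{13}$. Let $\Pi$ subtract the $\vr$-average in each of the three variables. The symmetrized kernel in $\cE_2$ is $\Pi(\mathsf t-\mathsf t^n)-(1-\Pi)\mathsf t^n$.

Let $d$ and $d'$ be the smallest and the largest of the three distances. As in \eqref{eq:r}, $|\mathsf t|+|\mathsf t^n|\le CN^{-2}d^{-1}d'^{-3}$. The two kernels agree if $d'\le d_1/2$. So $\Pi(\mathsf t-\mathsf t^n)\psi^{\otimes3}$ has norm $\lesssim N^{-2}d_1^{-1}=N^{-3/2-\epsilon}$. Each projection $p_j$ gains a further factor $N^{-1/2}$, because $|\psi|^2-\vr=O(N^{-1/2})$.

The kernel $(1-\Pi)\mathsf t^n$ consists of averages of $\mathsf t^n$. As $g^n$ is odd and supported in $|x|\le d_1$, its convolution with a smooth function is $O(d_1^2/N)$. Moreover $\|g^n\|_1\le Cd_1/N$, $\|g^n\|_2\le CN^{-1/2}$, and $|g^n|*|g^n|\le CN^{-2}|x|^{-1}\mathbf 1(|x|\le2d_1)$. Hence an average of $\mathsf t^n$ in one variable has weighted $L^2$ norm $\lesssim N^{-2}d_1^{1/2}$. An average in two or three variables is $\lesssim N^{-2}d_1^3$.

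Lemmas \ref{lm:J} and \ref{lm:sym} now give $\|\cE_2\|\lesssim N^{-\epsilon}+d_1^{1/2}+Nd_1^3$, which is small.

\emph{The pair term.} Let $B'=(N-1)\mathcal B-B$ and $\mathsf e_N=\frac N2\la\ph^{\otimes2},B'\ph^{\otimes2}\ra$. The function $\omega'=(N-1)w-\omega$ satisfies $\|\omega'\|_1\le C\ell/N$, and $\|\,|x|\nabla\omega'\|_2+\|\nabla\omega'\|_{4/3}$ is small. The operator $B'$ consists of the following terms:
\begin{itemize}
\item $U(\omega-1)/N$, up to an error $\lesssim N^{-2}$;
\item the terms of $B$ that are linear in $\omega$, with $\omega$ replaced by $\omega'$;
\item a function bounded by $C\ell^2N^{-1}(1+|x_1-x_2|^{-1})$;
\item a kernel with vanishing $\vr$-marginals, whose weighted $L^2$ norm is small by Young's inequality.
\end{itemize}
This gives \eqref{eq:eN}. Now let $b'=(B'-2\mathsf e_N/N)\psi^{\otimes2}$. In the terms containing $\omega'$, we move derivatives onto smooth factors whenever a variable is integrated. We find that $\|b'\|$, $N^{1/2}\|p_2b'\|$ and $N\|p_1p_2b'\|$ are all small. By Lemma \ref{lm:sym}, $\frac1{N-1}\sum B'_{ij}\Phi-\mathsf e_N\Phi$ is small. This proves \eqref{eq:conj}.

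The same computation applies to $N-3$ or $N-4$ particles, with the scalar terms changed by $O(1)$. Then \eqref{eq:bath} follows from Lemma \ref{lm:G} and from (S1), applied to the term containing $r$.
\end{proof}

\subsection{Bounds for the slow correction}

Let $I=\{1,2,3\}$ and $X=Nx_I$. The function $\wt w-w^n$ in \eqref{eq:Z} is $O(1/R)$. Its first derivatives are $O(1)$ and its second derivatives are $O(N^{1/2})$. With Lemma \ref{lm:J} we get, for $|X|\le CR$,
\begin{equation}\label{eq:ZXi}
\|Z_I-\ph(\bar x_I)^3\Xi_I\|_{(3)}\lesssim N^{-1/2}+|X|/N .
\end{equation}

\begin{lemma}\label{lm:slow}
The vector $\Psi_s$ is small. Up to a small error,
\[
(i\partial_t-H_N)\Psi_s=N^2\sum_Ir(Nx_I)Z_I-N^2\sum_Is(Nx_I)\,\ph(\bar x_I)^3\Xi_I .
\]
\end{lemma}

\begin{proof}
By Hardy's inequality, $\|u\|\lesssim RD^{1/2}$ and $\|\la x_\alpha\ra^{-1}u\|\lesssim D^{1/2}$. So $\Psi_s$ is small by (S1). Let $W_I$ be the interaction inside $I$. Then
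\[
(H_N-i\partial_t)(uZ_I)=N^2(r-s+e)Z_I-2N\sum_{i\in I}(\nabla_iu)\cdot\nabla_iZ_I+u\,(H_N-W_I-i\partial_t)Z_I ,
\]
where $u$, $\nabla_iu$, $r$, $s$ and $e$ are evaluated at $X$.

Denote by $\mathbb E$ the average over $x_l$. Then $\mathbb E|\nabla F_{il}|+\mathbb E|\nabla F_{il}|^2\lesssim1/N$. Hence $\|\nabla_iZ_I\|_{(3)}\lesssim1$, and by (S1) the gradient term contributes $\lesssim N^{-1/2+3\epsilon}D^{1/2}$.

For the last term we claim that
\begin{equation}\label{eq:links}
\|(H_N-W_I-i\partial_t)Z_I\|_{(3)}\lesssim N^{1/2+3\epsilon}+N\sum_\alpha\la x_\alpha\ra^{-2}.
\end{equation}
The part in which the operator acts only on $\Xi_I$ is covered by \eqref{eq:bath}. The terms with two derivatives on the first two products' smooth factors, $e^{-(\wt w-w^n)}$ and $\psi(x_i)$, are $\lesssim N^{1/2}$. The remaining terms involve a link $F_{il}$ with $i\in I$ and $l\notin I$. They are of four kinds.
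\begin{itemize}
\item The terms $(V_N-\Delta_i-\Delta_l-i\partial_t)F_{il}$ sum to $\lesssim1$, by \eqref{eq:scat}.
\item The products of $\nabla F_{il}$ with the gradient of a smooth factor sum to $\lesssim1$.
\item In $\nabla_iF_{il}\cdot\nabla_iF_{il'}$ and $\nabla_lF_{il}\cdot\nabla_lF_{ll'}$, with $l'\notin I\cup\{l\}$, the sum over $l'$ has conditional norm $\lesssim1$. The triangle inequality in $l$ then gives $\lesssim N^{1/2}$.
\item In $\nabla_lF_{il}\cdot\nabla_lF_{jl}$, with $\alpha=\{i,j\}\subset I$, one of the two distances is at least $|x_i-x_j|/2$. So one factor is $\lesssim1+N\la x_\alpha\ra^{-2}$, and the sum of the other over $l$ has norm $\lesssim1$.
\end{itemize}
This proves \eqref{eq:links}. By (S1), the last term contributes $\lesssim N^{-1/2+7\epsilon}D^{1/2}$.

We turn to $N^2\sum_IeZ_I$. In Lemma \ref{lm:sym}, the sets $A\ne I$ contribute $\lesssim N^{1/2}\|e\|\lesssim N^{-\epsilon}$. For $A=I$ we use \eqref{eq:ZXi}, and we replace $\bar\psi(x_i)$ by $\bar\psi(\bar x_I)$. Since $\|e\|_1\le CR^3\|e\|\lesssim R^2$, the contribution is
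\[
\lesssim N^5\cdot N^{-6}\Big(\Big|\int e\Big|+\frac RN\|e\|_1\Big)\lesssim N^{-1/5}.
\]

Finally, we replace $Z_I$ by $\ph(\bar x_I)^3\Xi_I$ in the term containing $s$. By \eqref{eq:ZXi} and (S2), the error is $\lesssim N^2N^{-3/2}N^{-1/2}\|s\|\lesssim D^{-1/2}$.
\end{proof}

\subsection{Bounds for the fast corrections}

\begin{lemma}\label{lm:fast}
The vectors $\Psi_f$ and $\Psi_c$ are small. Up to a small error,
\[
(i\partial_t-H_N)(\Psi_f+\Psi_c)=N^2\sum_Is(Nx_I)\,\ph(\bar x_I)^3\Xi_I .
\]
\end{lemma}

\begin{proof}
Recall that $\eta^{-1/2}=N^{1/2+\epsilon}$. By (S3), $\|\Psi_f\|\lesssim N^{-1+\epsilon}$. Separating the centre of mass of $I$, we find, up to a negligible error,
\begin{align*}
(i\partial_t-H_N)\Psi_f={}&N^2\sum_I(s+i\eta u_f)\ph^3\,\Xi_I+\sum_I\sum_{l\notin I}\sum_{i\in I}V_N(x_i-x_l)\,u_f\ph^3\,\Xi_I\\
&-\sum_Iu_f\Big[\Big(i\partial_t+\tfrac13\Delta_{\bar x}-\sum_{i\in I}\Vx(x_i)\Big)\ph^3\Big]\Xi_I-\sum_Iu_f\ph^3(i\partial_t-H_{I^c})\Xi_I .
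\end{align*}
Here $\ph$ is evaluated at $\bar x_I$.

By the second part of (S3), the term with $i\eta u_f$ is $\lesssim N^{1/2}\eta^{1/2}=N^{-\epsilon}$. With \eqref{eq:bath}, the last term is $\lesssim N^{-1/2+4\epsilon}$. In the third term we use $|\Vx(x_i)|\le C(\la\bar x_I\ra^2+|X|^2/N^2)$ and the first part of (S3). This gives $\lesssim N^{-1/2+5\epsilon}$.

In the collision term, the kernel $V(X_i-X_l)u_f$ has norm $\lesssim\eta^{-1/2}$. Each of its terms is grouped, or almost grouped with a fast particle. By Lemma \ref{lm:J}, $\Xi_I-\ph(x_l)\Xi_{I\cup\{l\}}$ has norm $\lesssim N^{-1/2}$ at fixed $x_l$. So we can replace $\Xi_I$ by $\ph(x_l)\Xi_{I\cup\{l\}}$, with an error $\lesssim N^2N^{-5/2}\eta^{-1/2}N^{-1/2}=N^{-1/2+\epsilon}$.

After this replacement, the collision term cancels against the part of $(i\partial_t-H_N)\Psi_c$ in which $-N^2\hh_4$ acts on $u_c$. By Lemma \ref{lm:four}(ii), (S2) and (S3), what is left is $\lesssim N^{-1/2}D^{-1/2}\eta^{-1/2}=N^{\epsilon}D^{-1/2}$. This is small.

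By Lemma \ref{lm:four}(i) and the first part of (S3), $\|\Psi_c\|\lesssim N^{-3/2+\epsilon}D^{1/2}$. Each remaining term of $(i\partial_t-H_N)\Psi_c$ obeys this bound multiplied by $N$:
\begin{itemize}
\item a gradient on $u_c(N\,\cdot)$, paired with a gradient on the factors $\ph$, costs $N$;
\item the other derivatives of the factors $\ph$, and $\Vx$, cost at most $N^{4\epsilon}$;
\item the operator $i\partial_t-H_{(I\cup\{l\})^c}$ costs $N^{1/2+3\epsilon}$, by \eqref{eq:bath};
\item the interaction $\sum_{l'}V_N(x_i-x_{l'})$ with the other particles has conditional norm $\lesssim N$.
\end{itemize}
All these terms are small.
\end{proof}

Adding Lemmas \ref{lm:conj}, \ref{lm:slow} and \ref{lm:fast}, we conclude that the trial state \eqref{eq:trial} satisfies
\begin{equation}\label{eq:key}
\|\Psi-\cJ\Phi\|+\big\|(i\partial_t-H_N)\Psi-\cJ(i\partial_t-\Hmf)\Phi\big\|\le CN^{-c}.
\end{equation}

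\subsection{Proof of Theorem \ref{thm:norm}}

For a symmetric Hilbert--Schmidt kernel $k$ with $\|k\|<1$ and for $y\in L^2$, let
\[
\cE(k,y)=\exp\Big(a^*(y)+\tfrac12\int k\,a^*a^*\Big)\Omega .
\]
Up to a factor, this vector is characterized by $a\,\cE=(y+ka^*)\cE$. It has norm at least one and depends continuously on $(k,y)$. If $\|k\|\le q<1$ and $\|k\|_{\rm HS}+\|y\|$ is bounded, then $\|e^{c\cN}\cE\|\le C$.

\emph{Step 1: the limiting equations.} Write the flow of \eqref{eq:lin} as $z\mapsto\mathsf u_tz+\mathsf v_t\bar z$, and let $h^{(2)}=h\otimes1+1\otimes h$. Take $k_0$ and $y_0$ as above and orthogonal to $\ph_0$. The system
\begin{equation}\label{eq:ric}
(i\partial_t-h^{(2)})k=K_2+K_1k+kK_1^T+k\bar K_2k,\qquad(i\partial_t-h)y=(K_1+k\bar K_2)y
\end{equation}
has a global mild solution, orthogonal to $\ph_t$. Indeed, $k_t=(\mathsf u_tk_0+\mathsf v_t)(\bar{\mathsf v}_tk_0+\bar{\mathsf u}_t)^{-1}$, and $\|k_t\|<1$ because the flow is symplectic.

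Let $\hat\omega=Q^{\otimes2}(\omega\ph^{\otimes2})$. Since $Q_t$ commutes with $i\partial_t-h_t$, equation \eqref{eq:scat} gives
\begin{equation}\label{eq:omega}
(i\partial_t-h^{(2)})\hat\omega=Q^{\otimes2}\big[U+2\nabla\omega\cdot(\nabla_1-\nabla_2)\big]\ph^{\otimes2}-K_2 .
\end{equation}
Let $\omega_1$ and $\hat\omega_1$ be these functions for $\ell=1$. The singular term $K_2$ cancels in the equation for $\kappa=k+\hat\omega_1$. Writing $k\bar K_2k=k\bar K_2(\kappa-\hat\omega_1)$, we see that $\kappa$ solves a linear equation with bounded coefficients and a Hilbert--Schmidt source. So $\kappa$ and $(i\partial_t-h^{(2)})\kappa$ are continuous with values in $L^2(\bR^6)$.

The propagator of $h_t$ preserves $\cS$. We approximate the initial data and the sources of $\kappa$ and $y$ by Schwartz functions. For each $\delta>0$ this gives $\kappa^\delta,y^\delta\in C^1([0,t_0];\cS)$, orthogonal to $\ph_t$, with $\kappa^\delta$ symmetric, such that $k^\delta=\kappa^\delta-\hat\omega_1$ and $y^\delta$ are within $\delta$ of $k$ and $y$ in $L^2$. They solve \eqref{eq:ric} up to errors of $L^2$ norm at most $\delta$.

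\emph{Step 2: an approximate solution for $\mathbb G$.} Fix a small $\delta$ and put $k'=k^\delta+\hat\omega$. Since $\omega_1-\omega$ is smooth, $k'$ is a Schwartz kernel, and each of its seminorms is bounded by a power of $1/\ell$. Moreover $k'\to k^\delta$ in $L^2$ as $N\to\infty$. Using $a\,\cE=(y+ka^*)\cE$, we find
\[
(i\partial_t-\mathbb G)\cE(k',y^\delta)=\Big[-\Theta_N+a^*(\rho_1)+\tfrac12\int\rho_2\,a^*a^*\Big]\cE(k',y^\delta).
\]
Here $\rho_2$ and $\rho_1$ are the residuals of $(k',y^\delta)$ in the system \eqref{eq:ric}, with $K_1$ replaced by $K_1^\ell$, the source $K_2$ by $K_2^\ell$, and $\bar K_2$ by the conjugate of $\wt K_2^\ell$. By \eqref{eq:omega} and Lemma \ref{lm:G}, both have norm at most $\delta+o(1)$.

The scalar is
\[
\Theta_N=\tfrac12\big\la B^*\ph^{\otimes2},k'+y^\delta\otimes y^\delta\big\ra+\tfrac12\int\vr\,\big((U\omega)*\vr\big)+O(\ell).
\]
The kernel $k^\delta_{\rm reg}=k^\delta+\omega_1\ph^{\otimes2}$ is a Schwartz function independent of $N$. We have $k'=k^\delta_{\rm reg}-(\omega_1-\omega)\ph^{\otimes2}$, up to an error $O(\ell^2)$ in $\cS$, and $\omega_1-\omega$ vanishes near zero. We insert \eqref{eq:Bphi}. The terms that could diverge add up to $\frac12\int\vr\,((U\omega_1)*\vr)$, and this is $O(\ell)$ because $\int U/|x|=0$. Hence, uniformly in $t$,
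\begin{equation}\label{eq:Theta}
\Theta_N\to\Theta^\delta=4\pi\aa\int\bar\ph(x)^2\big(k^\delta_{\rm reg}(x,x)+y^\delta(x)^2\big)dx .
\end{equation}

Now define
\[
\xi_N(t)=e^{-i\int_0^t\Theta_N}\,\mathbf 1\big(\cN\le\sqrt{\log N}\big)\,\cE(k',y^\delta),\qquad\xi^\delta(t)=e^{-i\int_0^t\Theta^\delta}\cE(k^\delta,y^\delta).
\]
The cutoff on $\cN$ produces errors of size at most $\ell^{-C}e^{-c\sqrt{\log N}}$, which tends to zero. So $\xi_N\to\xi^\delta$, and
\begin{equation}\label{eq:res}
\|(i\partial_t-\mathbb G)\xi_N\|\le C\delta\|\xi^\delta\|+o(1),
\end{equation}
with $C$ independent of $\delta$.

\emph{Step 3: superposition.} We expand $k'$ and $y^\delta$ in the functions $Q_te_j$, where the $e_j$ are Hermite functions, rescaled to be bounded in the finitely many seminorms that we use. The coefficients and their time derivatives have $\ell^1$ norm at most $\ell^{-C}$. Then we apply the identity
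\[
a^*(\zeta_1)\cdots a^*(\zeta_n)\Omega=\oint_{|\tau_j|=1/n}e^{a^*(\sum_j\tau_j\zeta_j)}\Omega\ \prod_j\frac{d\tau_j}{2\pi i\tau_j^2}.
\]
Since $n\le\sqrt{\log N}$, this writes $\xi_N(t)$ as a superposition of vectors $e^{a^*(z_t)}\Omega$, with $z$ uniformly bounded as required in \eqref{eq:prod}. The measure of the superposition and its time derivative have total variation $(\ell^{-1}\log N)^{C\sqrt{\log N}}=N^{o(1)}$.

Let $\Psi(t)$ be the same superposition of the trial states \eqref{eq:trial}, and let $\Phi=e^{i\theta_N}\cI_t\xi_N$. By linearity, \eqref{eq:key} and the first estimate of Lemma \ref{lm:G} hold for these vectors, with small errors.

The exceptional events of Lemma \ref{lm:J} concern the function $\cJ$, which does not depend on $z$. They contribute a small amount for each product state, hence also for the superposition. Off these events, $\cJ$ is bounded, respectively close to one. With \eqref{eq:res}, we obtain
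\[
\|\Psi-e^{i\theta_N}\cU_{N,t}^*\xi^\delta\|=o(1),\qquad\|(i\partial_t-H_N)\Psi\|\le C\delta\|\xi^\delta\|+o(1).
\]

\emph{Step 4: conclusion.} Let $\mathbb W_{N,t}=e^{-i\theta_N}\cU_{N,t}e^{-itH_N}\cU_{N,0}^*$. Duhamel's formula gives, uniformly in $t$,
\[
\|\mathbb W_{N,t}\xi^\delta(0)-\xi^\delta(t)\|\le C\delta\int_0^t\|\xi^\delta(s)\|ds+o(1).
\]
Since $\mathbb W_{N,t}$ is a contraction, Gronwall's lemma bounds $\xi^\delta(t)$ uniformly in $\delta$. As $\xi^\delta(0)\to\cE(k_0,y_0)$, it follows that $\xi^\delta(t)$ is a Cauchy family as $\delta\to0$, and that
\begin{equation}\label{eq:lim}
\lim_{N\to\infty}\mathbb W_{N,t}\,\cE(k_0,y_0)=\lim_{\delta\to0}\xi^\delta(t)
\end{equation}
uniformly in $t$. The right side is a multiple of $\cE(k_t,y_t)$. It is continuous in $t$, and it depends on $V$ only through $\aa$.

The vectors $\cE(0,y_0)$ span a dense subspace. So $\mathbb W_{N,t}$ converges strongly, uniformly in $t$, to an isometry $\mathbb U_t$.

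For $k_0=0$, the operator $\mathsf v_t=k_t\bar{\mathsf u}_t$ is Hilbert--Schmidt. By Shale's theorem, the flow of \eqref{eq:lin} has a unitary implementation $\mathbb V_t$. The relation $a\,\cE=(y+ka^*)\cE$ shows that $\mathbb V_t$ also maps $\cE(0,y_0)$ to a multiple of $\cE(k_t,y_t)$. Thus every $\cE(0,y_0)$ is an eigenvector of the isometry $\mathbb V_t^*\mathbb U_t$. No two of these vectors are orthogonal, so all the eigenvalues agree. Hence $\mathbb U_t$ equals $\mathbb V_t$ up to a phase. \qed

\subsection{Proof of Theorem \ref{thm:meta}}

We replace $\Vx$ by $\Vx-\mu$, so that $\ph_t=\ph$ is constant in time. The minimizer $\ph$ is a Schwartz function and the ground state of $h$. On $\{\ph\}^\perp$ we therefore have $A=h+K_1\ge c(1-\Delta)$, and $K_2=K_1\ge0$. So $A^{-1/2}K_2A^{-1/2}$ is Hilbert--Schmidt with norm less than one.

By \cite[Theorem 1]{NNS}, these two properties imply that \eqref{eq:lin} is diagonalized by a unitarily implementable Bogoliubov transformation. This defines $\mathbb H$ and its ground state $\cE(k,0)$. By Theorem \ref{thm:norm}, $\mathbb U_t$ equals $e^{-it\mathbb H}$ up to a phase. We compute this phase on $\cE(k,0)$.

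The kernel $k$ is a constant solution of \eqref{eq:ric}. So $\kappa=k+\hat\omega_1$ is a constant mild solution of a Schr\"odinger equation with a constant source in $L^2$. Hence $\kappa$ belongs to the domain of $h^{(2)}$, which is contained in $H^2(\bR^6)$. In Step 1 we can therefore take $y^\delta=0$ and a constant $\kappa^\delta$ converging to $\kappa$ in the graph norm.

The restriction to the diagonal is continuous from $H^2(\bR^6)$ to $L^2(\bR^3)$. So the last term of \eqref{eq:LHY} is well defined, and it is the limit $\Theta$ of the numbers $\Theta^\delta$ in \eqref{eq:Theta}. By \eqref{eq:lim}, $\mathbb U_t=e^{-it(\mathbb H+\Theta)}$.

Restoring $\mu=e_{\rm GP}+4\pi\aa\int\ph^4$ and the phase $\theta_N$, the total energy shift is
\[
N\mu-4\pi\aa(N+1)\int\ph^4+\Theta=E_N .
\]
This proves the convergence for $t\geq0$. Negative times follow by complex conjugation. The statement on spectral measures follows from L\'evy's continuity theorem. \qed

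\end{document}
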